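\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ep}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dist}{\operatorname{dist}}

\title{Lumley's criterion for bead-spring polymers coupled to a stochastic Navier--Stokes fluid}
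\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study finitely extensible dumbbells that are stretched by, and exert their stress on, a randomly forced Navier--Stokes fluid on the two- or three-dimensional torus. In the limit of long polymers we prove that the stationary states of the coupled system undergo a coil-stretch transition governed by Lumley's time criterion, at every viscosity, concentration and positive center-of-mass diffusivity. If the relaxation rate of the polymers exceeds the Lagrangian Lyapunov exponent of the pure solvent, the limiting flow is Newtonian. If it is smaller, the polymers absorb a non-vanishing share of the injected power, although their contribution to the viscosity tends to zero. Their back reaction then holds the Lyapunov exponent at the relaxation rate, as predicted by Balkovsky, Fouxon and Lebedev, up to an explicit error inversely proportional to the concentration.

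In two dimensions the threshold is a single number. In three dimensions the results hold for all stationary weak solutions, and the two phases lie on either side of the range of exponents of the Newtonian stationary states. We show that this range is bounded away from zero.
\end{abstract}

\section{Introduction}

A few parts per million of a long flexible polymer can change a turbulent flow by an amount of order one. The standard account of when this happens, and so of the onset of drag reduction, is the \emph{time criterion} of Lumley \cite{Lum69,Lum73}: the molecules uncoil and begin to act on the fluid once the flow stretches them faster than they relax. In this paper we prove the criterion for the usual kinetic model of a dilute solution, with the action of the polymers on the fluid included.

A polymer is represented by two beads joined by a spring. Its center of mass $X_t$ and its connector $R_t$, the latter measured in units of the maximal extension, satisfy
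\begin{equation}\label{eq:dumbbell}
\begin{aligned}
dX_t&=u(t,X_t)\,dt+\sqrt{2\kappa}\,dB_t,\\
dR_t&=\big(\nabla u(t,X_t)R_t-\nabla\Phi(R_t)\big)\,dt+\sqrt{2\ep}\,d\tilde B_t .
\end{aligned}
\end{equation}
Here $B$ and $\tilde B$ are independent Brownian motions, and
\[
\Phi(r)=-\tfrac{\gamma}{2}\log(1-|r|^2)
\]
is the finitely extensible nonlinear elastic (FENE) potential with relaxation rate $\gamma$. The velocity obeys
\begin{equation}\label{eq:fluid}
du+(u\cdot\nabla u+\nabla p-\nu\Delta u)\,dt=\nabla\cdot\sigma\,dt+dW,\qquad \nabla\cdot u=0,
\end{equation}
where $W$ is a Wiener process on finitely many Fourier modes. The stress $\sigma(t,x)$ is the concentration $n$ times the average of $R_t\otimes\nabla\Phi(R_t)$ over the polymers at $x$. In a fluid at rest a polymer has size of order $\sqrt{\ep/\gamma}$, and the polymers add about $n\ep/2\gamma$ to the viscosity. Long molecules correspond to $\ep\to0$. The question is whether they leave any trace on the stationary flow in this limit.

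\bigskip

Most of the theory concerns the passive problem, in which $\sigma$ is dropped from \eqref{eq:fluid}. Balkovsky, Fouxon and Lebedev \cite{BFL00} and Chertkov \cite{Che00} identified the relevant stretching rate as the Lagrangian Lyapunov exponent $\lambda$, so that the transition should occur at Weissenberg number $\lambda/\gamma=1$. Explicit calculations are possible when the velocity is white in time \cite{CMV05}, and scaling limits of such models are derived rigorously in \cite{FT24,BT26}. Mattingly, McKinley and Pillai \cite{MMP12} proved geometric ergodicity for a passive pair of beads with a repulsive spring in a stochastic Stokes flow. Their pair is ergodic for all parameters, and they left open how to obtain both a coiled and a stretched regime in a fluid that is correlated in time. Positivity of $\lambda$ for the two-dimensional stochastic Navier--Stokes equations was later proved by Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS22}, and for finitely many forced modes by Cooperman and Rowan \cite{CR24}.

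For the coupled problem, the physical theory \cite{BFL00,BFL01} makes two predictions. The back reaction should be negligible below the transition. Above it, and at high enough concentration, the polymers should take part of the energy flux and reduce the Lyapunov exponent of the flow to $\gamma$. A reduction of the exponent is indeed seen in simulations \cite{BCM03}. The mathematical literature on the coupled FENE system provides global weak solutions \cite{BS11,Mas13} and convergence to equilibrium or to simple steady flows \cite{JLLO06}. We know of no earlier proof of either prediction.

\bigskip

We prove both predictions for \eqref{eq:dumbbell}--\eqref{eq:fluid}, without truncating the fluid and without closing the kinetic equation. In three dimensions only weak solutions are available, so the argument cannot rest on a Markov semigroup or a Harris theorem. We work with shift-invariant measures on a space of trajectories.

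The general idea that a transverse Lyapunov exponent decides between persistence and extinction, and the use of empirical measures to show it, come from \cite{Ben18,HN18}; see \cite{HS26} for recent applications to finite-dimensional fluid models. Our treatment of the exponent uses Ledrappier's invariance principle \cite{Led86}, as in \cite{BBPS22}, and the continuity argument of Furstenberg and Kifer \cite{FK83}. Two further ingredients are needed here. The first is a rigidity lemma for Brownian tracers, which gives positivity and continuity of the exponent for velocity fields that merely have finite dissipation. The second is an exit-time argument that rules out self-sustained stretched states. It requires neither a linearization about the Newtonian flow nor a small concentration.

\subsection{Structure of the paper and overview of results}

Section \ref{sec:model} defines stationary solutions. The main results are stated at the start of Section \ref{sec:onset}. Theorem \ref{thm:lumley} is the time criterion, and Theorem \ref{thm:saturation} is the saturation of the Lyapunov exponent. Theorem \ref{thm:2d} shows that in two dimensions there is one threshold, and that it tends to the classical Lagrangian exponent as $\kappa\to0$.

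Section \ref{sec:facts} lists some facts about weak solutions and tracers whose proofs are deferred to the appendices. Section \ref{sec:chaos} studies the Lyapunov exponent. The stretched and coiled phases are treated in Sections \ref{sec:stretched} and \ref{sec:coiled}, saturation in Section \ref{sec:saturation}, and the planar case in Section \ref{sec:2d}. Section \ref{sec:general} covers the stochastic Stokes fluid and says what remains open.

\subsection{Definition of the model}\label{sec:model}

Let $d\in\{2,3\}$ and $\T^d=\R^d/\mathbb Z^d$. Let $H$ be the space of mean-zero, divergence-free fields in $L^2(\T^d)$, and let $V=H\cap H^1$. We write $\|\cdot\|$ for the $L^2$ norm, $|M|$ for the operator norm of a matrix, and $(\nabla u)_{ij}=\partial_ju_i$. The forcing and its mean power are
\begin{equation}\label{eq:noise}
W_t=\sum_{j=1}^m e_jW^j_t,\qquad \cI=\frac12\sum_{j=1}^m\|e_j\|^2,
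\end{equation}
where the $e_j\in H$ are trigonometric polynomials and the $W^j$ are independent standard Brownian motions. Let $H_0$ be the span of the $e_j$. The following assumption is in force throughout.

\begin{assumption}\label{a:lie}
The matrices $\nabla e_j(x)$, for $1\le j\le m$ and $x\in\T^d$, generate the Lie algebra $\mathfrak{sl}_d(\R)$.
\end{assumption}

For $d=3$ the three shears $(\sin2\pi x_2,0,0)$, $(0,\sin2\pi x_3,0)$ and $(0,0,\sin2\pi x_1)$ are enough. In Theorem \ref{thm:2d} we use the stronger condition of \cite{HM06}.

\begin{assumption}\label{a:hm}
The dimension is $2$, and the $e_j$ are nonzero multiples of the fields $\mathbf k^\perp\cos(2\pi\mathbf k\cdot x)$ and $\mathbf k^\perp\sin(2\pi\mathbf k\cdot x)$, $\mathbf k\in\mathcal K$. The finite set $\mathcal K$ is disjoint from $-\mathcal K$, generates $\mathbb Z^2$, and contains two vectors of different lengths.
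\end{assumption}

We fix $\nu,\gamma>0$. The other parameters satisfy $n>0$, $\kappa>0$ and $0\le\ep\le\gamma/10$. Write $\nabla\Phi(r)=g(r)r$ with $g(r)=\gamma/(1-|r|^2)$, and set $\Phi=g=|\nabla\Phi|=\infty$ on the unit sphere. Direct computation gives $g-\gamma=|r||\nabla\Phi|$ and $\Delta\Phi=d\,g+2|\nabla\Phi|^2/\gamma$, together with
\begin{equation}\label{eq:fene}
\gamma^2|r|^2\le2\gamma\Phi\le\gamma(g-\gamma)\le|\nabla\Phi|^2,\qquad
0\le\ep\Delta\Phi\le3\gamma\ep+\tfrac12|\nabla\Phi|^2 .
\end{equation}

The polymers at time $t$ are described by an element $\psi_t$ of the compact space $\mathcal M$ of probability measures on $\T^d\times\{|r|\le1\}$ whose first marginal is Lebesgue measure. We write $\psi_t=dx\,\psi_t(x,dr)$ and $\psi_t(\varphi)=\int\varphi\,d\psi_t$, and define
\begin{gather*}
\sigma(t,x)=n\int r\otimes\nabla\Phi(r)\,\psi_t(x,dr),\qquad \Sigma=\nu\nabla u-u\otimes u+\sigma,\\
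a(t)=\psi_t(|r|^2),\qquad q(t)=\psi_t(|\nabla\Phi|^2),\qquad \cD(t)=\nu\|\nabla u(t)\|^2+\tfrac n2\,q(t).
\end{gather*}
Thus $a$ is the mean square extension and $\cD$ measures the dissipation. By \eqref{eq:fene} and the Cauchy--Schwarz and Poincar\'e inequalities,
\begin{equation}\label{eq:stress}
\|\sigma\|\le n\sqrt q,\qquad \|\sigma\|_{L^1}\le n\min\big(\sqrt{aq},\,q/\gamma\big),\qquad \|\Sigma\|_{L^1}\le C(1+\cD),
\end{equation}
where $C$ depends only on $\nu$ and $\gamma$.

Trajectories $\omega=(u,\psi,W)$ belong to the Polish space
\[
\Omega=L^2_\loc(\R;H)\times C(\R;\mathcal M)\times\{W\in C(\R;H_0):W_0=0\}.
\]
The shift is $\theta_s\omega=(u(s+\cdot),\psi_{s+\cdot},W_{s+\cdot}-W_s)$. The $\sigma$-algebra $\cF_t$ is generated by $u$, $\psi$ and the increments of $W$ on $(-\infty,t]$.

\begin{defn}\label{def:solution}
A trajectory is a \emph{weak solution} on an open interval $J$ if $\cD\in L^1_\loc(J)$ and, in the sense of distributions on $J$,
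\begin{gather}
\frac d{dt}\langle u-W,v\rangle=-\int\Sigma:\nabla v\,dx,\label{eq:ns}\\
\frac d{dt}\psi_t(\varphi)=\psi_t\big(u\cdot\nabla_x\varphi+\kappa\Delta_x\varphi+(\nabla u\,r-\nabla\Phi)\cdot\nabla_r\varphi+\ep\Delta_r\varphi\big),\label{eq:fp}\\
\frac d{dt}\Big(\tfrac12\|u-W\|^2+n\psi_t(\Phi)\Big)+\cD\le3\gamma n\ep+\int\Sigma:\nabla W\,dx\label{eq:energy}
\end{gather}
for all smooth $v\in H$ and all $\varphi\in C^2$.

A \emph{stationary solution} is a shift-invariant probability measure $\mu$ on $\Omega$, carried by weak solutions on $\R$, under which $(W_t)_{t\ge0}$ has the law \eqref{eq:noise} and is independent of $\cF_0$. The set of stationary solutions is denoted by $\cS(\ep,n,\kappa)$.
\end{defn}

Inequality \eqref{eq:energy} is what one obtains by formally testing with $u-W$ and $n\Phi$ and using \eqref{eq:fene}. We call a stationary solution \emph{Newtonian} if $\ep=0$ and $\psi_t\equiv dx\otimes\delta_0$, and we identify it with the law of $(u,W)$. The set $\cN$ of Newtonian solutions does not depend on $n$, $\gamma$ or $\kappa$. It consists of the stationary martingale solutions of the Navier--Stokes equations (cf.\ \cite{FG95}) that satisfy the energy inequality. All of these sets are nonempty by Fact \ref{f:compact} below.

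For a time-dependent quantity $f$ we abbreviate $\E_\mu\int_0^1f\,dt$ to $\E_\mu f$, and we write $\E_k$ for $\E_{\mu_k}$. The mean power that the fluid spends on the polymers is
\[
\Pi[\mu]=\E_\mu\int\sigma:\nabla u\,dx .
\]

\section{Onset of the back reaction}\label{sec:onset}

We first define the Lyapunov exponent. A \emph{tracer} of $u\in L^2_\loc(\R;V)$ is a weak solution of the first equation in \eqref{eq:dumbbell} such that each $X_t$ is uniformly distributed. Its law $\bP_u$ exists and is unique (Fact \ref{f:tracer}). Along a tracer, $\nabla u(t,X_t)$ is locally square integrable, so the equation
\[
\dot F_t=\nabla u(t,X_t)F_t,\qquad F_0=\mathrm{Id},
\]
defines matrices $F_t\in SL_d(\R)$. Put $G_T(u)=\bE_u\log|F_T|$. Then $0\le G_T(u)\le\int_0^T\|\nabla u\|\,dt$. If $u$ is stationary under $\mu$ and $\E_\mu\|\nabla u\|^2<\infty$, subadditivity allows us to define
\begin{equation}\label{eq:lambda}
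\lambda[\mu]=\lim_{T\to\infty}\frac{\E_\mu G_T}T=\inf_{T>0}\frac{\E_\mu G_T}T .
\end{equation}
The extreme Lagrangian Lyapunov exponents of the pure solvent are
\[
\lambda^-_\kappa=\inf_{\mu\in\cN}\lambda[\mu],\qquad \lambda^+_\kappa=\sup_{\mu\in\cN}\lambda[\mu].
\]
They do not depend on the spring or on the concentration.

\begin{theorem}[Lumley's criterion]\label{thm:lumley}
Let $d\in\{2,3\}$ and $\kappa>0$. Then $0<\lambda_\kappa^-\le\lambda_\kappa^+\le\sqrt{\cI/\nu}$. Let $n>0$, and let $\mu_k\in\cS(\ep_k,n,\kappa)$ with $0<\ep_k\to0$. The sequence $\mu_k$ is tight, and the following hold.
\begin{enumerate}
\item \emph{Coiled phase.} If $\gamma>\lambda^+_\kappa$, then $\E_ka\to0$, $\E_k\|\sigma\|_{L^1}\to0$, and every limit point of $\mu_k$ is Newtonian.
\item \emph{Stretched phase.} If $\gamma<\lambda^-_\kappa$, then $\liminf\E_ka>0$, and under no limit point is the law of $(u,W)$ Newtonian. Moreover, there is $c>0$, independent of $n$, such that
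\begin{equation}\label{eq:power}
\Pi[\mu]\ge c\min(1,n)\quad\text{for all }\mu\in\cS(\ep,n,\kappa)\text{ with }0<\ep\le\frac c{\max(1,n)} .
\end{equation}
\end{enumerate}
\end{theorem}

The second theorem concerns the exponent of the polymeric flow itself.

\begin{theorem}[Saturation of the Lyapunov exponent]\label{thm:saturation}
For every $\gamma>0$ and every sequence $\mu_k$ as in Theorem \ref{thm:lumley},
\[
\min(\gamma,\lambda_\kappa^-)\le\liminf_{k\to\infty}\lambda[\mu_k]\le\limsup_{k\to\infty}\lambda[\mu_k]\le\gamma+\frac{2\cI}{n\gamma}.
\]
\end{theorem}

The upper bound involves neither $\nu$ nor $\kappa$. In the stretched phase the effective Weissenberg number $\lambda[\mu_k]/\gamma$ therefore ends up in $[1,1+2\cI/(n\gamma^2)]$, however large the Newtonian one may be.

Under Assumption \ref{a:hm}, weak solutions of the Navier--Stokes equations are pathwise unique and have a unique invariant measure \cite{HM06}. Hence $\cN$ has one element, and we write $\lambda_\kappa=\lambda^\pm_\kappa$. This solution is smooth in space and satisfies $\nu\E\|\nabla u\|^2=\cI$. Its exponent $\lambda_0$ for tracers without diffusion is positive \cite{CR24}. In homogeneous turbulence, drag reduction is commonly measured by the relative decrease of the viscous dissipation \cite{PMP06}, which here is
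\[
\mathrm{DR}[\mu]=1-\frac{\nu\,\E_\mu\|\nabla u\|^2}{\cI}.
\]

\begin{theorem}[The sharp threshold in two dimensions]\label{thm:2d}
Suppose that Assumption \ref{a:hm} holds.
\begin{enumerate}
\item Let $\mu_k$ be as in Theorem \ref{thm:lumley}. If $\gamma>\lambda_\kappa$, then $\mathrm{DR}[\mu_k]\to0$ and $\Pi[\mu_k]\to0$. If $\gamma<\lambda_\kappa$, then $\liminf\mathrm{DR}[\mu_k]>0$.
\item $\lambda_\kappa\to\lambda_0$ as $\kappa\to0$.
\item If $\gamma<\lambda_0$, there is $c>0$ such that \eqref{eq:power} holds for all $n>0$ and all $\kappa\in(0,c]$. If $\gamma>\lambda_0$, then $\Pi[\mu]/n\to0$, uniformly over $\mu\in\cS(\ep,n,\kappa)$, as $(\ep,n,\kappa)\to0$ in any manner.
\end{enumerate}
\end{theorem}

\subsection{Facts about weak solutions and tracers}\label{sec:facts}

The first three facts are proved in Appendix \ref{app:weak}, and the last three in Appendix \ref{app:tracer}.

\begin{fact}[Energy]\label{f:energy}
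Let $\mu\in\cS(\ep,n,\kappa)$. The energy $\cE=\frac12\|u\|^2+n\psi(\Phi)$ has a left-continuous version, and the following hold.
\begin{enumerate}
\item There is $K$ such that, with conditional probability at least $3/4$ given $\cF_0$, we have $\int_0^t\cD\le2\cE(0)+K(1+t)$ for all $t\ge0$.
\item $\E_\mu\cD\le\cI+3\gamma n\ep$ and $\frac n2\E_\mu q-3\gamma n\ep\le\Pi[\mu]\le n\E_\mu q$. If $n\ep\le1$, then $\E_\mu q$ is bounded independently of $\ep$, $n$ and $\kappa$.
\item If $\ep=0$, then $\mu(\cE(0)\le\eta)>0$ for every $\eta>0$.
\end{enumerate}
\end{fact}

We call a law of $u$ \emph{admissible} if it is stationary, $\E\|\nabla u\|^2<\infty$, and almost surely no proper Lie subalgebra of $\mathfrak{sl}_d(\R)$ contains $\nabla u(t,x)$ for almost all $(t,x)\in(0,\infty)\times\T^d$.

\begin{fact}[Compactness and existence]\label{f:compact}
The sets $\cS(\ep,n,\kappa)$ and $\cN$ are nonempty. Let $\mu_k\in\cS(\ep_k,n_k,\kappa_k)$ with $n_k\ep_k$ bounded.
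\begin{enumerate}
\item The laws of $(u,W)$ are tight, and under every limit point the law of $u$ is admissible. In particular every stationary solution has an admissible velocity law.
\item If $n_k\ep_k\to0$ and $n_k\E_kq\to0$, these limit points are Newtonian.
\item If $n_k=n$, $\kappa_k=\kappa$ and $\ep_k\to\ep$, then $\mu_k$ is tight and its limit points belong to $\cS(\ep,n,\kappa)$.
\end{enumerate}
\end{fact}

\begin{fact}[Empirical measures]\label{f:empirical}
There is a Borel set $\Omega_*\subset\Omega$ with the following properties.
\begin{enumerate}
\item If $(W_t)_{t\ge0}$ is an $(\cF_t)$-Wiener process with the law \eqref{eq:noise} under $\mu$, then $\mu(\Omega_*\mid\cF_0)\ge3/4$.
\item Let $\omega_k\in\Omega_*$ be weak solutions on $(0,\infty)$ with parameters $(\ep,n,\kappa)$. Suppose that $\int_0^t\cD\le K(1+t)$ for all $t\ge0$ and all $k$, and let $\tau_k\to\infty$. Then the measures $\tau_k^{-1}\int_0^{\tau_k}\delta_{\theta_s\omega_k}\,ds$ are tight, and their limit points belong to $\cS(\ep,n,\kappa)$.
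\end{enumerate}
\end{fact}

\begin{fact}[Tracers]\label{f:tracer}
Each $u\in L^2_\loc(\R;V)$ has a tracer on $\R$. Its law $\bP_u$ is unique, Markov, and measurable in $u$. Write $\bP_{u,x}$ for this law conditioned on $X_0=x$.
\begin{enumerate}
\item Let $X$ be a tracer on $[0,\infty)$ in a filtration $(\cG_t)$ for which $(B,\tilde B)$ is a Brownian motion. Given $\cG_0$, the process $X$ has law $\bP_{u,X_0}$ and is independent of $\tilde B$.
\item On $[0,t]$, the relative entropy of $\bP_u$ with respect to the driftless law $\bP_0$ is $(4\kappa)^{-1}\int_0^t\|u\|^2ds$.
\item Square integrable functions of $X|_{(-\infty,s]}$ and of $X|_{[s+t,\infty)}$ have correlation coefficient at most $e^{-4\pi^2\kappa t}$ in absolute value.
\end{enumerate}
\end{fact}

\begin{fact}[Stability]\label{f:stability}
\leavevmode
\begin{enumerate}
\item Let $u^k$ be random fields with $\sup_k\E\int_0^T\|\nabla u^k\|^2dt<\infty$ for every $T$. Given $u^k$, let $X^k$ be a tracer on $[0,\infty)$ with noise $B^k$ and diffusivity $\kappa_k\to\kappa\ge0$, and put $A^k_t=\int_0^t\nabla u^k(s,X^k_s)\,ds$. Suppose that $u^k\to u$ in law, in $L^2_\loc(\R;H)$ if $\kappa>0$ and in $L^2_\loc(\R;V)$ if $\kappa=0$. Then $(u^k,X^k,B^k,A^k)$ is tight. In every limit, $X$ is a tracer of $u$ with noise $B$, and $A_t=\int_0^t\nabla u(s,X_s)\,ds$.
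\item Let $A^k\to A$ and $Z^k\to Z$ be locally uniformly convergent continuous paths, with the variations of the $A^k$ uniformly bounded on bounded intervals. Then the solutions of $Y_t^k=Z^k_t+\int_0^tdA^k_s\,Y^k_s$ converge locally uniformly to the solution of the limiting equation.
\end{enumerate}
In particular, in the setting of (i) with $\kappa_k=\kappa>0$, we have $\E G_T(u^k)\to\E G_T(u)$.
\end{fact}

\begin{fact}[Dumbbell trajectories]\label{f:super}
If $\omega$ is a weak solution on $\R$, then \eqref{eq:dumbbell} has a weak solution on $[0,\infty)$ such that $(X_t,R_t)$ has law $\psi_t$ for every $t$. Its law depends measurably on $\omega$.
\end{fact}

When $\ep=0$, this solution is $R_t=\exp(-\int_0^tg(R_s)ds)F_tR_0$. Since $g\ge\gamma$,
\begin{equation}\label{eq:contract}
|R_t|\le e^{-\gamma t}|F_t|\,|R_0|,\qquad a(t)\le\bE_u\min\big(1,e^{-2\gamma t}|F_t|^2\big).
\end{equation}

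We will often condition on invariant events. Such an event can be approximated by events depending on a bounded time interval, and these can be shifted as far as we like. It therefore agrees almost surely with an event of the remote past, and with one of the remote future. In particular, \emph{a stationary solution conditioned on an invariant event of positive probability is again a stationary solution}. Admissibility is clearly preserved as well.

\subsection{Irreducibility and Lagrangian chaos}\label{sec:chaos}

In this section $\kappa>0$ is fixed, $\mu$ is an admissible law, and $(u,X)$ has the stationary law $\mu(du)\bP_u(dX)$. By the last paragraph and Fact \ref{f:tracer}(iii), a bounded invariant function of $(u,X)$ has zero variance given $u$. Thus invariant functions depend on $u$ alone. In particular, Kingman's theorem gives $t^{-1}\log|F_t|\to\lambda(u)$ almost surely, with $\E_\mu\lambda(u)=\lambda[\mu]$.

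Let $\cY$ be either a Grassmannian of nonzero proper subspaces of $\R^d$, or the space of probability measures on the projective space $\mathbb P^{d-1}$ with the $1$-Wasserstein distance. The group $SL_d(\R)$ acts continuously on the compact space $\cY$ and has no common fixed point. Moreover
\begin{equation}\label{eq:action}
\dist(My,y)\le C\min(1,|M-\mathrm{Id}|).
\end{equation}

\begin{lemma}[Rigidity]\label{lem:rigid}
There is no measurable $\cY$-valued function $y(u,x)$ such that, for each $t>0$, we have $y(\theta_tu,X_t)=F_t\,y(u,X_0)$ almost surely.
\end{lemma}

\begin{proof}
Suppose there is one. In a short time $t$ the tracer moves a distance $\sqrt t$, while $y$ moves only a distance $t$. We first show that this forces $y$ to be independent of $x$.

Let $X$ and $X'$ be tracers with the same starting point, independent given $(u,X_0)$, and put $f=\dist(y(\theta_tu,X_t),y(\theta_tu,X'_t))$. Since $|F_t-\mathrm{Id}|\le\exp(\int_0^t|\nabla u(s,X_s)|ds)-1$, the bound \eqref{eq:action} gives $\E f\le Ct$.

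Let $P$ be the law of $(u,X,X')$, with the tracers restricted to $[0,t]$. Let $Q$ be the same law with the drift removed from both tracers. By Fact \ref{f:tracer}(ii), the relative entropy of $P$ with respect to $Q$ is at most $Ct$. Relative entropy dominates the squared Hellinger distance, so
\[
\int f\,dQ\le2\int f\,dP+2\|f\|_\infty\int\big(\sqrt{dP}-\sqrt{dQ}\big)^2\le Ct .
\]
Define $w(h)=\E_\mu\int\dist(y(u,x),y(u,x+h))\,dx$, and let $Z$ be a standard Gaussian vector. By stationarity of $u$, the last estimate says that $\E w(\sqrt{4\kappa t}\,Z)\le Ct$. The function $w$ is subadditive. Hence, for every positive integer $N$,
\[
\E w(Z)\le N\,\E w(Z/N)\le C/N .
\]
So $w=0$ almost everywhere, and $y(u,x)=y(u)$ does not depend on $x$.

Now fix a typical $u$. Let $\mathsf H$ be the stabilizer of $y(u)$. It is a proper closed subgroup of the connected group $SL_d(\R)$, so its Lie algebra $\mathfrak h$ is proper. Take two fully independent tracers, with deformation matrices $F$ and $F'$. Both $F_t$ and $F_t'$ send $y(u)$ to $y(\theta_tu)$. Thus $M_t=(F'_t)^{-1}F_t$ lies in $\mathsf H$ for all rational $t>0$, and by continuity for all $t>0$. Differentiating, we find for almost every $t$ that
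\[
M_t^{-1}\dot M_t=F_t^{-1}\big(\nabla u(t,X_t)-\nabla u(t,X_t')\big)F_t\in\mathfrak h .
\]
Average over $X'$. Since $X'_t$ is uniform and $\int\nabla u\,dx=0$, we get $F_t^{-1}\dot F_t\in\mathfrak h$. Hence $F_t\in\mathsf H$, and $\nabla u(t,X_t)=F_t(F_t^{-1}\dot F_t)F_t^{-1}\in\mathfrak h$. As $X_t$ is uniform, this contradicts admissibility.
\end{proof}

We combine this lemma with the following theorem of Ledrappier \cite{Led86}, in the formulation of \cite{AV10}. Let $\theta$ be an invertible measure-preserving map of a standard probability space. Let $M$ be an $SL_d(\R)$-valued random variable, with $\log|M|$ integrable, that generates a cocycle whose Lyapunov exponents all vanish. Let $\mathcal B$ be a $\sigma$-algebra such that $\theta^{-1}\mathcal B\subset\mathcal B$, the translates of $\mathcal B$ generate the whole $\sigma$-algebra, and $M$ is $\mathcal B$-measurable. Then every random probability measure $\pi$ on $\mathbb P^{d-1}$ with $\pi\circ\theta=M\pi$ is $\mathcal B$-measurable modulo null sets.

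\begin{prop}\label{prop:exponent}
Let $\mu$ be admissible.
\begin{enumerate}
\item \emph{Irreducibility.} For almost every $(u,x)$ and every $v\ne0$, we have $t^{-1}\log|F_tv|\to\lambda(u)$, $\bP_{u,x}$-almost surely.
\item \emph{Positivity.} $\lambda(u)>0$ almost surely.
\item \emph{Continuity.} If stationary laws $\mu_k$ with $\sup_k\E_k\|\nabla u\|^2<\infty$ converge to $\mu$ on $L^2_\loc(\R;H)$, then $\lambda[\mu_k]\to\lambda[\mu]$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) By Oseledets' theorem, $S=\{v:\limsup t^{-1}\log|F_tv|<\lambda(u)\}$ is a proper subspace, all other vectors grow at the rate $\lambda(u)$, and $S\circ\theta_t=F_tS$. Put
\[
p(u,x,v)=\bP_{u,x}(v\in S),\qquad p^*(u,x)=\max_{|v|=1}p(u,x,v).
\]
The maximum is attained because $p$ is upper semicontinuous in $v$. The set $L(u,x)=\{v:p(u,x,v)=1\}$ is a proper subspace. Applying the Markov property to the conditional law of $S$ gives, simultaneously for all $v$,
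\begin{equation}\label{eq:mart}
p(\theta_tu,X_t,F_tv)=\bP_{u,x}\big(v\in S\bigm|X|_{[0,t]}\big).
\end{equation}
It follows that $F_tL(u,X_0)\subset L(\theta_tu,X_t)$. The dimensions of the two sides have the same law, so equality holds, and $\dim L$ is an invariant function of $u$. Conditioning on its value and using Lemma \ref{lem:rigid}, we conclude that $L=\{0\}$. In other words, $p^*<1$ almost everywhere.

By \eqref{eq:mart}, the sequence $p^*(\theta_tu,X_t)$, $t\in\mathbb N$, is a bounded submartingale, so it converges. It is also stationary, so it is almost surely constant in $t$. Suppose that $p(u,x,v)>0$ for some $v\neq0$. By L\'evy's zero-one law, \eqref{eq:mart} tends to $1$ with positive $\bP_{u,x}$-probability. This forces $p^*(u,x)=1$. Hence $p^*=0$ almost everywhere.

(ii) If the claim fails, we may condition so that $\lambda(u)=0$ almost surely. All exponents then vanish, since $\det F_t=1$. As $\mathbb P^{d-1}$ is compact, there is a random probability measure $\pi$ with $\pi\circ\theta_t=F_t\pi$ almost surely for each $t$ \cite[Theorem 1.5.10]{Arn98}. Apply Ledrappier's theorem to $\theta_1$, with $\mathcal B$ generated by $(u,X|_{[0,\infty)})$. Apply it also to $\theta_{-1}$, with $\mathcal B$ generated by $(u,X|_{(-\infty,0]})$. We find that $\pi$ is measurable with respect to both $\sigma$-algebras. They are independent given $(u,X_0)$, so $\pi$ is a function of $(u,X_0)$. This contradicts Lemma \ref{lem:rigid}.

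(iii) Fact \ref{f:stability} and the infimum in \eqref{eq:lambda} give $\limsup\lambda[\mu_k]\le\lambda[\mu]$. For the converse, pass to a subsequence along which $\lambda[\mu_k]$ converges. Fix a unit vector $v$ and let $\ell_k(t)=\E_k\log|F_tv|$. Then $|\ell_k(t)|\le Ct$ and $\limsup_t\ell_k(t)/t\le\lambda[\mu_k]$. Let $s$ be uniform on $[0,N_k]$ and independent of $(u,X)$, and put $v^k=F_{-s}^{-1}v/|F_{-s}^{-1}v|$. If $N_k$ is large enough, stationarity gives
\[
\E_k\log|F_Tv^k|=\frac1{N_k}\Big(\int_{N_k}^{N_k+T}\ell_k-\int_0^T\ell_k\Big)\le T\lambda[\mu_k]+\frac1k\qquad\text{for all }T\le k .
\]
By Fact \ref{f:stability} we may pass to a joint limit in law, in which $v^k$ tends to some $v^\infty$. The logarithms are bounded in $L^2$, so $\E\log|F_Tv^\infty|\le T\lim\lambda[\mu_k]$. The noise $(B_t)_{t\ge0}$ remains a Brownian motion when $(u,X_0,v^\infty)$ is included in the initial $\sigma$-algebra, since this holds for each $k$. By Fact \ref{f:tracer}(i) and part (i), $T^{-1}\log|F_Tv^\infty|\to\lambda(u)$ almost surely. These ratios are bounded in $L^2$, and therefore $\lambda[\mu]\le\lim\lambda[\mu_k]$.
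\end{proof}

The set $\cN$ is compact by Fact \ref{f:compact}, and $\lambda[\cdot]$ is continuous and positive on it. Hence $\lambda^-_\kappa>0$. Fact \ref{f:energy}(ii) gives $\lambda_\kappa^+\le\sqrt{\cI/\nu}$, and Fact \ref{f:compact}(iii) gives the tightness of $\mu_k$. This proves the opening assertions of Theorem \ref{thm:lumley}.

\subsection{The stretched phase}\label{sec:stretched}

In a stationary state the springs must on average undo the stretching. To turn this into an inequality we have to allow for connectors at the thermal scale $\sqrt\ep$, whose direction is governed by the noise as much as by the flow.

\begin{prop}[Stretching balance]\label{prop:balance}
Let $\mu_k\in\cS(\ep_k,n_k,\kappa)$ with $0<\ep_k\to0$ and $n_k\ep_k\le1$. If the laws of $u$ converge to $\mu$, then
\begin{equation}\label{eq:balance}
\lambda[\mu]\le\liminf_{k\to\infty}\E_k\psi(g)\le\gamma+\frac1\gamma\liminf_{k\to\infty}\E_kq .
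\end{equation}
\end{prop}

\begin{proof}
The second inequality is \eqref{eq:fene}. For the first, we may assume that $\E_k\psi(g)$ converges to some $\bar g$. Sample a trajectory from $\mu_k$, and then $(X^k,R^k)$ from Fact \ref{f:super}. Define
\[
Y^k_t=\frac{R^k_t}{\sqrt{|R_0^k|^2+\ep_k}},\qquad \alpha_k=\frac{\sqrt{\ep_k}}{\sqrt{|R_0^k|^2+\ep_k}},\qquad \Gamma^k_t=\int_0^t\big(g(R^k_s)-\gamma\big)ds .
\]
Then $|Y_0^k|^2+\alpha_k^2=1$, and with $A^k$ as in Fact \ref{f:stability},
\[
dY^k=(dA^k-\gamma\,dt-d\Gamma^k)Y^k+\sqrt2\,\alpha_k\,d\tilde B^k .
\]
Since $g\le\gamma+|\nabla\Phi|$, Fact \ref{f:energy}(ii) bounds $\dot A^k$ and $\dot\Gamma^k$ in mean square, uniformly in $k$.

Let $h_k(r)=\log(|r|^2+\ep_k)$. By stationarity, the variable
\[
\Lambda^k_T=\log\big(|Y^k_T|^2+\alpha_k^2\big)=h_k(R_T^k)-h_k(R^k_0)
\]
has mean zero. We have $|r||\nabla h_k|\le2$, $\ep_k|\nabla h_k|^2\le1$ and $\ep_k|\Delta h_k|\le6$. It\^o's formula therefore gives $\E(\Lambda_T^k)^2\le C(1+T)^2$, uniformly in $k$.

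By Fact \ref{f:stability} and Skorokhod's theorem, we may assume that $u^k$, $\alpha_k$ and all the processes above converge almost surely. In the limit, $(B,\tilde B)$ is a Brownian motion in a filtration to which $X$ is adapted and whose initial $\sigma$-algebra contains $(u,X_0,Y_0,\alpha)$. On $\{\alpha>0\}$, the connectors $R^k=\sqrt{\ep_k}\,Y^k/\alpha_k$ tend to zero locally uniformly, so $\Gamma=0$. On $\{\alpha=0\}$, the equation for $Y$ has no noise. In both cases $Y_t=e^{-\Gamma_t}\tilde Y_t$, where
\[
\tilde Y_t=e^{-\gamma t}F_t\Big(Y_0+\sqrt2\,\alpha\int_0^te^{\gamma s}F_s^{-1}d\tilde B_s\Big).
\]
In both cases $\tilde\Lambda_T=\log(|\tilde Y_T|^2+\alpha^2)$ is finite and equals $\lim_k(\Lambda_T^k+2\Gamma_T^k)$. The $L^2$ bounds yield
\begin{equation}\label{eq:limit-balance}
\E\tilde\Lambda_T=2T(\bar g-\gamma),\qquad \E\tilde\Lambda_T^2\le C(1+T)^2 .
\end{equation}

It remains to bound $\tilde\Lambda_T$ from below. The law $\mu$ is admissible by Fact \ref{f:compact}(i). On $\{\alpha=0\}$ the vector $Y_0$ has unit length, so Fact \ref{f:tracer}(i) and Proposition \ref{prop:exponent}(i) give $\tilde\Lambda_T/T\to2(\lambda(u)-\gamma)$.

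On $\{\alpha>0\}$, condition on $(u,X,Y_0,\alpha)$. By Fact \ref{f:tracer}(i), $\tilde Y_T$ is then Gaussian. For $T\ge1$, the noise on $[0,1]$ alone contributes a covariance of at least $c\,e^{-2\gamma T}F_TF_T^\top$, where $c>0$ is random but independent of $T$. One component of $\tilde Y_T$ thus has variance at least $c\,e^{-2\gamma T}|F_T|^2$. Consequently $|\tilde Y_T|\ge T^{-1}e^{-\gamma T}|F_T|$ with conditional probability tending to one.

We have shown that the negative part of $\tilde\Lambda_T/T-2(\lambda(u)-\gamma)$ tends to zero in probability. By \eqref{eq:limit-balance} it does so in $L^1$, and $\bar g\ge\lambda[\mu]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lumley}(ii)]
Suppose that \eqref{eq:power} fails for every $c$. Then there are $\mu_k\in\cS(\ep_k,n_k,\kappa)$ with $0<\ep_k\max(1,n_k)\le1/k$ and $\Pi[\mu_k]\le\min(1,n_k)/k$. By Fact \ref{f:energy}(ii),
\[
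\max(1,n_k)\,\E_kq\le(2+6\gamma)/k .
\]
By Fact \ref{f:compact}(ii), a subsequence of the laws of $(u,W)$ converges to some $\mu\in\cN$. Proposition \ref{prop:balance} gives $\lambda^-_\kappa\le\lambda[\mu]\le\gamma$, a contradiction.

Now let $n$ be fixed, and let $\mu\in\cS(0,n,\kappa)$ be a limit point of the sequence in the theorem. Along the corresponding subsequence $\E_k\psi(g)\to\E_\mu\psi(g)$, because $\E_k\psi(g^2)$ is bounded. If $\E_\mu a=0$, then $\mu\in\cN$ and $\E_\mu\psi(g)=\gamma$, and \eqref{eq:balance} gives the same contradiction. Hence $\E_\mu a>0$, and $\Pi[\mu]>0$ by Fact \ref{f:energy}(ii). If the law of $(u,W)$ under $\mu$ were Newtonian, \eqref{eq:ns} would give $\int\sigma:\nabla v\,dx=0$ for all $v\in V$ and almost all $t$. This is incompatible with $\Pi[\mu]>0$.
\end{proof}

\subsection{The coiled phase}\label{sec:coiled}

The difficulty on this side is that stretched polymers might sustain a flow with a larger exponent than that of the solvent. We show that such a state cannot be stationary. A lull in the forcing lets the polymers coil. While they stay coiled the flow is statistically close to a Newtonian one, and it coils them further.

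\subsubsection{A law of large numbers in a fixed flow}

\begin{lemma}\label{lem:lln}
Let $u\in L^2_\loc(\R;V)$ and $\tau\ge T>0$. There is a random variable $Z$ such that
\[
\log|F_\tau|\le\frac1T\int_0^\tau G_T(\theta_su)\,ds+Z,\qquad \bE_uZ^2\le C\int_0^\tau\|\nabla u\|^2dt ,
\]
where $C$ depends only on $T$ and $\kappa$.
\end{lemma}

\begin{proof}
Let $\xi_s=\log|F_{s+T}F_s^{-1}|\ge0$. Then $\bE_u\xi_s=G_T(\theta_su)$ and $\bE_u\xi_s^2\le T\int_s^{s+T}\|\nabla u\|^2dt$. Cut $[0,\tau]$ at the points $s,s+T,s+2T,\dots$, use submultiplicativity of the norm, and average over $s\in[0,T]$. This gives
\[
\log|F_\tau|\le\frac1T\int_0^{\tau-T}\xi_s\,ds+\Big(\int_0^T+\int_{\tau-T}^\tau\Big)|\nabla u(t,X_t)|\,dt .
\]
The last term satisfies the required second moment bound. By Fact \ref{f:tracer}(iii), the correlation of $\xi_s$ and $\xi_{s'}$ is at most $\exp(-4\pi^2\kappa(|s-s'|-T)_+)$. So the variance of the first term is at most $C\int_0^{\tau-T}\bE_u\xi_s^2\,ds\le C\int_0^\tau\|\nabla u\|^2dt$.
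\end{proof}

\subsubsection{Absence of self-sustained states}

\begin{prop}\label{prop:extinct}
If $\gamma>\lambda_\kappa^+$, then $\cS(0,n,\kappa)=\cN$ for every $n>0$.
\end{prop}

\begin{proof}
Fix $b\in(\lambda^+_\kappa,\gamma)$. There is $\delta_0>0$ such that
\begin{equation}\label{eq:near}
\mu'\in\cS(0,n,\kappa)\ \text{ and }\ \E_{\mu'}a\le\delta_0\qquad\Longrightarrow\qquad\lambda[\mu']<b .
\end{equation}
Otherwise Fact \ref{f:compact}(iii) and Proposition \ref{prop:exponent}(iii) would produce a Newtonian solution with exponent at least $b$.

Suppose that $\mu\in\cS(0,n,\kappa)$ is not Newtonian. By Poincar\'e recurrence, the invariant event $\{\limsup_{t\to\infty}a(t)>\delta\}$ has positive probability for some $\delta\in(0,\delta_0]$. After conditioning, we may assume that it has probability one.

By Fact \ref{f:energy}(iii), the event $\{\cE(0)\le1/k\}\in\cF_0$ has positive probability. Given this event, the events in Facts \ref{f:energy}(i) and \ref{f:empirical}(i) occur together with probability at least $1/2$. We can therefore select one weak solution $\omega_k=(u_k,\psi^k,W^{(k)})\in\Omega_*$ for which
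\begin{equation}\label{eq:path}
a(0)\le\frac2{n\gamma k},\qquad \int_0^t\cD\le K(1+t)\ \text{ for all }t\ge0,\qquad \limsup_{t\to\infty}a(t)>\delta ,
\end{equation}
with $K$ independent of $k$. From now on these trajectories are fixed. Write $a_k$ for the mean square extension of $\omega_k$. For large $k$, let $\tau_k<\infty$ be the first positive time at which $a_k=\delta$.

By \eqref{eq:contract} and Markov's inequality, for every $N>0$,
\[
a_k(t)\le e^{2N}a_k(0)+\bP_{u_k}(\log|F_t|>N)\le e^{2N}a_k(0)+\frac1N\int_0^t\|\nabla u_k\|\,ds .
\]
With \eqref{eq:path}, this shows that $a_k\to0$ locally uniformly on $[0,\infty)$. Hence $\tau_k\to\infty$.

By Fact \ref{f:empirical}(ii), the empirical measures of $\omega_k$ on $[0,\tau_k]$ converge along a subsequence to some $\mu'\in\cS(0,n,\kappa)$. Since $a_k\le\delta$ on $[0,\tau_k]$, we have $\E_{\mu'}a\le\delta$. By \eqref{eq:near} there is $T$ with $\E_{\mu'}G_T<bT$. The dissipation bound in \eqref{eq:path} lets us apply Fact \ref{f:stability} to the empirical measures, and we obtain
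\[
\lim_{k\to\infty}\frac1{\tau_k}\int_0^{\tau_k}G_T(\theta_su_k)\,ds=\E_{\mu'}G_T<bT .
\]
Lemma \ref{lem:lln} and Chebyshev's inequality now give $\bP_{u_k}(\log|F_{\tau_k}|>b\tau_k)\le C/\tau_k$ for large $k$. By \eqref{eq:contract},
\[
\delta=a_k(\tau_k)\le e^{-2(\gamma-b)\tau_k}+C/\tau_k\longrightarrow0 ,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lumley}(i)]
By Fact \ref{f:compact}(iii) and Proposition \ref{prop:extinct}, every limit point of $\mu_k$ is Newtonian. Hence $\E_ka\to0$. By \eqref{eq:stress} and Fact \ref{f:energy}(ii), $\E_k\|\sigma\|_{L^1}\le n(\E_ka\,\E_kq)^{1/2}\to0$.
\end{proof}

\subsection{Saturation of the Lyapunov exponent}\label{sec:saturation}

\begin{proof}[Proof of Theorem \ref{thm:saturation}]
It suffices to treat a subsequence converging to some $\mu\in\cS(0,n,\kappa)$. Then $\lambda[\mu_k]\to\lambda[\mu]$ by Proposition \ref{prop:exponent}(iii). Fact \ref{f:energy}(ii) gives $\limsup\E_kq\le2\cI/n$, so the upper bound follows from \eqref{eq:balance}.

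For the lower bound, suppose that the invariant event $\{\lambda(u)<\min(\gamma,\lambda^-_\kappa)\}$ has positive probability, and let $\mu'$ be $\mu$ conditioned on it. By \eqref{eq:contract}, $a(t)\to0$ almost surely under $\mu'$. By stationarity $a\equiv0$. Thus $\mu'$ is Newtonian and $\lambda[\mu']<\lambda^-_\kappa$, which is impossible.
\end{proof}

\subsection{Two dimensions and vanishing diffusivity}\label{sec:2d}

Suppose that Assumption \ref{a:hm} holds. Cooperman and Rowan \cite{CR24} prove that, for the Navier--Stokes equations and tracers with $\kappa=0$, the Feller process $(u(t),X_t,v_t)$ with $v_t=F_tv/|F_tv|$ has a unique stationary measure, and that the top exponent $\lambda_0$ is a positive constant. This supplies the following substitute for Proposition \ref{prop:exponent}(i).

\begin{lemma}\label{lem:zero}
Let $(u,W)$ have the Newtonian law, and let $X$ be a tracer with $\kappa=0$. Let $v$ be a random unit vector such that $(u|_{(-\infty,0]},X_0,v)$ is independent of $(W_t)_{t\ge0}$. Then $t^{-1}\log|F_tv|\to\lambda_0$ almost surely.
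\end{lemma}

\begin{proof}
By Oseledets' theorem the limit exists and is at most $\lambda_0$. Its mean is the limit of $t^{-1}\int_0^t\E[v_s\cdot\nabla u(s,X_s)v_s]\,ds$. Since $u$ is stationary, the time-averaged laws of the Markov process are tight and the integrand is uniformly integrable. These laws converge to the unique stationary measure, so the mean is the same for every $v$ allowed in the lemma. For $v$ uniform and independent of everything else, it equals $\lambda_0$. A variable that is at most $\lambda_0$ and has mean $\lambda_0$ equals $\lambda_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2d}]
(i) By Fact \ref{f:energy}(ii),
\[
\cI\cdot\mathrm{DR}[\mu_k]+3\gamma n\ep_k\ge\tfrac n2\E_kq\ge\tfrac12\Pi[\mu_k].
\]
If $\gamma<\lambda_\kappa$, the claim follows from \eqref{eq:power}. If $\gamma>\lambda_\kappa$, then $\mu_k$ converges to the Newtonian solution, and lower semicontinuity gives $\liminf\nu\E_k\|\nabla u\|^2\ge\cI$. Hence $\mathrm{DR}[\mu_k]\to0$ and $\E_kq\to0$. By Fact \ref{f:energy}(ii), $\Pi[\mu_k]\to0$ as well.

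(ii) and (iii). Consider $\mu_k\in\cS(\ep_k,n_k,\kappa_k)$ with
\begin{equation}\label{eq:regime}
\kappa_k\to0,\qquad n_k\ep_k\to0,\qquad n_k\E_kq\to0 .
\end{equation}
By Fact \ref{f:compact}(ii), the laws of $(u,W)$ converge to the Newtonian one. In a Skorokhod representation, $\nabla u^k\to\nabla u$ weakly in $L^2$ with respect to probability, space and any bounded time interval. Also $\limsup\nu\E_k\|\nabla u\|^2\le\cI=\nu\E\|\nabla u\|^2$. The convergence is therefore strong, and Fact \ref{f:stability} applies with $\kappa=0$.

Apart from Fact \ref{f:stability}, the proofs of Propositions \ref{prop:exponent}(iii) and \ref{prop:balance} use the positivity of the limiting diffusivity in two ways. The first is to identify the law of $X$ and its independence from $\tilde B$. This is now immediate, because $X$ is a function of $(u,X_0)$. The second is to show that $v^\infty$, and $Y_0$ on $\{\alpha=0\}$, grow at the top rate. For each $k$, the vector $v^k$ or the pair $(Y^k_0,\alpha_k)$, taken jointly with $X^k_0$ and the past of $u^k$, is independent of the future forcing. This independence passes to the limit, so Lemma \ref{lem:zero} applies.

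Both proofs therefore remain valid under \eqref{eq:regime}, with $\lambda_0$ as the limiting exponent. The first, applied with every $\mu_k$ Newtonian, gives (ii). The second gives $\lambda_0\le\gamma+\gamma^{-1}\liminf\E_kq$ when $0<\ep_k\to0$. The proof of \eqref{eq:power} can then be repeated with $\kappa_k\le1/k$, which gives the first statement of (iii).

Finally let $\gamma>\lambda_0$ and $(\ep_k,n_k,\kappa_k)\to0$. Then \eqref{eq:regime} holds because $\E_kq$ is bounded. By Fact \ref{f:stability}, the connectors $R^k$ converge in law along subsequences to $R_t=e^{-\gamma t-\Gamma_t}F_tR_0$, with $\Gamma\ge0$ as in Section \ref{sec:stretched}. Hence $\limsup\E_ka\le\E\min(1,e^{-2\gamma t}|F_t|^2)$ for every $t$, and so $\E_ka\to0$. The strong convergence of $\nabla u^k$ makes $|\nabla u^k|^2$ uniformly integrable. Therefore
\[
|\Pi[\mu_k]|/n_k\le(\E_kq)^{1/2}\big(\E_k\psi(|\nabla u|^2|r|^2)\big)^{1/2}\longrightarrow0 .\qedhere
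\]
\end{proof}

\subsection{The Stokes fluid and remaining questions}\label{sec:general}

If the term $u\otimes u$ is removed from $\Sigma$, the solvent becomes the stochastic Stokes fluid used in \cite{MMP12}, and every estimate in the proofs of Theorems \ref{thm:lumley} and \ref{thm:saturation} still holds. The set $\cN$ then consists of one Gaussian law, which satisfies $\nu\E\|\nabla u\|^2=\cI$. So these two theorems and Theorem \ref{thm:2d}(i) hold with a single threshold, for $d=2$ and $d=3$, under Assumption \ref{a:lie} alone.

For the three-dimensional Navier--Stokes equations we do not decide the range $\lambda_\kappa^-\le\gamma\le\lambda^+_\kappa$. It reduces to a point if the Newtonian stationary solution is unique, which is an open problem. Our constants come from compactness, so the proofs give no rate in $\ep$ and do not exclude long-lived stretched transients in the coiled phase. At a fixed concentration, we obtain the coiled phase with $\kappa$ held fixed as $\ep\to0$. The joint limit is covered only as stated in Theorem \ref{thm:2d}(iii). Finally, the torus has no walls and the forcing has no mean, so our results concern the transfer of dissipation to the polymers and say nothing about a friction factor.

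\appendix

\section{Weak solutions}\label{app:weak}

\subsection{Energy estimates}

\begin{proof}[Proof of Fact \ref{f:energy}]
By \eqref{eq:energy}, the function $\tilde\cE=\frac12\|u-W\|^2+n\psi(\Phi)$ has a left-continuous version of locally bounded variation, and \eqref{eq:energy} can be integrated between any two times. By \eqref{eq:ns}, the projection of $u-W$ on $H_0$ is absolutely continuous. Apply It\^o's formula to $\cE-\tilde\cE=\langle u-W,W\rangle+\frac12\|W\|^2$. The terms $\int\Sigma:\nabla W$ cancel, and for $t\ge0$ we get
\[
\cE(t)+\int_0^t\cD\le\cE(0)+(\cI+3\gamma n\ep)t+M_t,\qquad M_t=\int_0^t\langle u,dW\rangle .
\]
We have $\langle M\rangle_t\le C_0\int_0^t\cD$. Let $\beta\in(0,1)$. By the exponential martingale inequality, outside an event of conditional probability at most $e^{-2\beta N/C_0}$,
\[
(1-\beta)\int_0^t\cD\le\cE(0)+(\cI+3\gamma n\ep)t+N\qquad\text{for all }t\ge0 .
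\]
Taking $\beta=1/2$ proves (i). Letting $N\to\infty$ and then $\beta\to0$ shows that $\limsup t^{-1}\int_0^t\cD\le\cI+3\gamma n\ep$ almost surely. The ergodic theorem then gives the bound on $\E_\mu\cD$.

Let $\zeta$ be a smooth function with $\zeta(s)=s$ near $0$ and $\zeta$ constant for large $s$. Use $\varphi=N\zeta(\Phi/N)$ in \eqref{eq:fp}. The left side has mean zero by stationarity. Letting $N\to\infty$, dominated convergence gives
\[
\Pi[\mu]=n\,\E_\mu\psi\big(|\nabla\Phi|^2-\ep\Delta\Phi\big).
\]
The bounds on $\Pi$ follow from \eqref{eq:fene}. Combining the lower one with \eqref{eq:stress} gives $\frac12\E_\mu q\le3\gamma\ep+(\E_\mu q\,\E_\mu\|\nabla u\|^2)^{1/2}$. This completes (ii).

For (iii), choose $K$ with $\mu(\cE(0)\le K)>0$. By independence, the event
\[
\{\cE(0)\le K\}\cap\Big\{\sup_{0\le t\le T}\|W_t\|_{C^1}\le\rho\Big\}
\]
has positive probability for all $T,\rho>0$. On this event, the right side of \eqref{eq:energy} is at most $C\rho(1+\cD)$ on $[0,T]$, and $\tilde\cE\le C(\cD+\rho^2)$. For small $\rho$ it follows that $\frac d{dt}\tilde\cE\le-c\tilde\cE+C\rho$. Hence $\cE(T)\le2Ke^{-cT}+C\rho$. This is at most $\eta$ if $T$ is large and $\rho$ is small, and $\cE(T)$ has the same law as $\cE(0)$.
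\end{proof}

\subsection{Compactness}

\begin{lemma}\label{lem:compact}
Let $\omega_k=(u_k,\psi^k,W^{(k)})$ be weak solutions on a bounded interval $J$, with parameters $(\ep_k,n_k,\kappa_k)$. Suppose that $\int_J\cD$ is bounded and that $W^{(k)}\to W$ uniformly on $J$. Along a subsequence, the following hold.
\begin{enumerate}
\item $u_k\to u$ in $L^2(J;H)$, and $u-W$ has bounded variation in $H^{-3}$.
\item If $n_k\ep_k\to0$ and $n_k\int_Jq\to0$, then $(u,dx\otimes\delta_0,W)$ is a weak solution with $\ep=0$.
\item If $n_k=n$, $\kappa_k=\kappa$ and $\ep_k\to\ep$, then $\psi^k\to\psi$ uniformly, and $(u,\psi,W)$ is a weak solution with parameters $(\ep,n,\kappa)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sequence $u_k-W^{(k)}$ is bounded in $L^2(J;V)$. By \eqref{eq:stress} and \eqref{eq:ns}, its time derivative is bounded in $L^1(J;H^{-3})$. The Aubin--Lions--Simon lemma \cite{Sim87} gives (i). In case (ii), both $\sigma_k$ and $n_k\psi^k(\Phi)$ tend to zero in $L^1$. So \eqref{eq:ns} and \eqref{eq:energy} pass to the limit, by weak lower semicontinuity of the viscous dissipation.

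In case (iii), \eqref{eq:fp} bounds $\frac d{dt}\psi^k_t(\varphi)$ in $L^2(J)$, so the Arzel\`a--Ascoli theorem gives a uniform limit $\psi$. The functional $q$ is lower semicontinuous in $\psi$. Near the unit sphere, $\Phi$ and $|\nabla\Phi|$ are $o(|\nabla\Phi|^2)$, so they are uniformly integrable with respect to $\psi^k_t\,dt$. Thus \eqref{eq:ns}, \eqref{eq:energy} and the terms of \eqref{eq:fp} that do not contain $u$ pass to the limit.

For the remaining terms it suffices to consider smooth test functions of product form. Given a smooth function $\phi(r)$, the moments $m_k(t,x)=\int\phi(r)\,\psi^k_t(x,dr)$ are uniformly bounded. They satisfy
\[
(\partial_t-\kappa\Delta)m_k=-\nabla\cdot(u_km_k)+f_k,\qquad |f_k|\le C\Big(1+|\nabla u_k|+\int|\nabla\Phi|\,\psi^k_t(x,dr)\Big).
\]
The right side of the equation is bounded in $L^2(J;H^{-1})$. Hence $m_k$ is bounded in $L^2(J;H^1)\cap H^1(J;H^{-1})$, and it converges strongly in $L^2(J\times\T^d)$. Its products with $u_k$ and with the weakly convergent $\nabla u_k$ therefore converge.
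\end{proof}

\begin{proof}[Proof of Fact \ref{f:compact}(i)--(iii)]
By Fact \ref{f:energy}(ii), the variables $\int_{-N}^N\cD$ are tight for each $N$. Lemma \ref{lem:compact} then gives the tightness assertions. Apply Skorokhod's theorem jointly with these variables, and with $n_k\int_{-N}^Nq$ in case (ii). The lemma shows that the limits satisfy the stated equations. Stationarity, the law of $W$ and its independence from the past are all preserved under weak limits.

It remains to check admissibility. Almost surely $u-W$ has locally bounded variation in $H^{-3}$, and the quadratic variation of $W$ on $[0,1]$ along dyadic partitions is $\sum_je_j\otimes e_j$. Fix such a trajectory. Suppose that a linear functional $\ell$ on matrices annihilates $\nabla u(t,x)$ for almost all $t>0$ and $x$. Then the continuous path $t\mapsto\ell(\nabla W_t)$ has bounded variation, and hence zero quadratic variation. So $\ell(\nabla e_j)\equiv0$ for all $j$. Thus any linear space containing almost all values of $\nabla u$ contains every $\nabla e_j(x)$, and Assumption \ref{a:lie} applies.
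\end{proof}

\begin{proof}[Proof of Fact \ref{f:empirical}]
Choose a countable multiplicative family of bounded continuous functions $f$ on $\Omega$ that contains $1$ and generates $\cF_0$. Choose a countable family of bounded continuous functions $\chi$, each depending on $W|_{[0,l]}$ for some $l$, that determines convergence in law of $(W_t)_{t\ge0}$. Let $\bar\chi$ be the mean of $\chi$ under \eqref{eq:noise}. Enumerate the products $f\cdot(\chi-\bar\chi)$ as $h_1,h_2,\dots$.

Let $\mu$ be as in (i). For $s\ge0$, the variable $h_i\circ\theta_s$ is $\cF_{s+l}$-measurable and has mean zero given $\cF_s$. So the average $\bar h_i(t)=t^{-1}\int_0^th_i\circ\theta_s\,ds$ satisfies $\E_\mu[\bar h_i(t)^2\mid\cF_0]\le C_i/t$, with $C_i$ independent of $\mu$. Apply Chebyshev's inequality at the times $t=1,4,9,\dots$, and use the boundedness of $h_i$ between them. We obtain times $t_{ij}$, independent of $\mu$, such that
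\[
\mu\Big(\sup_{t\ge t_{ij}}|\bar h_i(t)|>1/j\Bigm|\cF_0\Big)\le2^{-i-j-2},\qquad i,j\ge1 .
\]
Let $\Omega_*$ be the complement of the union of these events. This proves (i).

Let $\mu_k$ be the empirical measures in (ii). Then $\mu_k(h_i)\to0$ for each $i$, and $\mu_k$ differs from its shift by $s$ by at most $2|s|/\tau_k$ in total variation. Taking $f=1$, we see that the law of $W$ converges to the two-sided Wiener law. Outside a set of $\mu_k$-measure at most $N/\tau_k$, the trajectory is a weak solution on $(-N,N)$, and $\int_{-N}^N\cD$ has bounded mean there. As in the preceding proof, $\mu_k$ is tight and its limit points are carried by weak solutions. They are shift-invariant and annihilate every $h_i$. Hence they are stationary solutions.
\end{proof}

\subsection{Existence of stationary solutions}

We now prove the first sentence of Fact \ref{f:compact}. Let $H_k\supset H_0$ be the space of trigonometric polynomials in $H$ of degree at most $k$, for large $k$. Let $\chi_k(r)\in[0,1]$ be a smooth cutoff, compactly supported in the open unit ball and equal to $1$ for $|r|\le1-1/k$. Seek $u\in C([0,\infty);H_k)$, with $u(0)=0$, that satisfies \eqref{eq:ns} for $v\in H_k$. Here $\psi_t$ is the law, for fixed $W$, of the solution of \eqref{eq:dumbbell} with $X_0$ uniform and $R_0=0$. We insert the factor $\chi_k$ both in the stretching term $\nabla u\,r$ and in the integrand defining $\sigma$.

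For a given $u$, the generator applied to $\Phi$ is bounded above on bounded time intervals, by \eqref{eq:fene}. So $R$ never reaches the sphere. Since $\Phi$ is convex, the solutions driven by the same Brownian motions in two bounded fields $u$ and $u'$ satisfy
\[
|X_t-X'_t|+|R_t-R'_t|\le C\int_0^t\|u-u'\|\,ds
\]
on bounded time intervals. The truncated stress integrand is Lipschitz. Picard iteration therefore gives, for each path $W$, a unique local solution that depends on $W$ in a nonanticipating way. It\^o's formula for $\Phi(R_t)$ yields \eqref{eq:energy}, because the two truncated coupling terms cancel. By Gronwall's inequality the solution is global. Extend $(u,\psi)$ by its initial value for $t<0$.

The proofs of Facts \ref{f:energy}(i) and \ref{f:empirical}(i) apply to these approximations, with constants independent of $k$. So for each $k$ there is an approximate trajectory $\omega_k\in\Omega_*$ with $\int_0^t\cD\le K(1+t)$ for all $t\ge0$. Lemma \ref{lem:compact}(iii) also holds for the approximations. Indeed, the bound on $\int_Jq$ implies
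\[
\int_J\psi^k_t\big((1-\chi_k)(1+|\nabla\Phi|)\big)\,dt\longrightarrow0,
\]
so the cutoffs disappear in the limit. The proof of Fact \ref{f:empirical}(ii), with $\tau_k=k$, now produces an element of $\cS(\ep,n,\kappa)$. If $\ep=0$, then $R\equiv0$ and this element is Newtonian.

\section{Tracers}\label{app:tracer}

\begin{proof}[Proof of Fact \ref{f:stability}]
(i) Since $X^k_t$ is uniform given $u^k$, the drift of $X^k$ and the derivative of $A^k$ are bounded in mean square on bounded intervals. This gives tightness. The conditional uniformity of $X_t$ passes to the limit. So does the independence of the increments of $B$ from $u$ and from the past.

Let $J_\eta$ be spatial mollification at scale $\eta$. The time integrals of $J_\eta u^k(s,X^k_s)$ and $\nabla J_\eta u^k(s,X^k_s)$ are continuous functions of $(u^k,X^k)$, so they converge. It remains to show that the corresponding integrals of $v=u^k-J_\eta u^k$ and of $\nabla v$ are small in probability as $\eta\to0$, uniformly in $k$, and likewise for the limit. For $v$ itself this follows from $\|v\|\le C\eta\|\nabla u^k\|$, and so $X$ is a tracer. For $\nabla v$ it follows from tightness in $L^2_\loc(\R;V)$ if $\kappa=0$.

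If $\kappa>0$ we use the It\^o--Tanaka trick. Let $X$ be a tracer of a deterministic field $u$, and let $v$ be smooth. Solve $\partial_s\varphi+\kappa\Delta\varphi=\partial_iv_j$ on $[0,t]$ with $\varphi(t)=0$. The energy estimate for this equation reads
\[
\|\varphi(0)\|^2+\kappa\int_0^t\|\nabla\varphi\|^2ds\le\frac1\kappa\int_0^t\|v\|^2ds .
\]
By It\^o's formula,
\[
\int_0^t\partial_iv_j(s,X_s)\,ds=-\varphi(0,X_0)-\int_0^t\nabla\varphi(s,X_s)\cdot\big(u(s,X_s)\,ds+\sqrt{2\kappa}\,dB_s\big).
\]
Since each $X_s$ is uniform, it follows that
\[
\bE\Big|\int_0^t\nabla v(s,X_s)\,ds\Big|\le C_\kappa\big(1+\|u\|_{L^2(0,t;H)}\big)\|v\|_{L^2(0,t;H)} ,
\]
where $C_\kappa$ is locally bounded in $\kappa>0$. By density this holds for all $v\in L^2(0,t;V)$. It bounds the mean of the remaining error by $C\eta$.

(ii) We have
\[
Y^k_t-Y_t=Z^k_t-Z_t+\int_0^td(A^k-A)\,Y+\int_0^tdA^k\,(Y^k-Y).
\]
The first integral tends to zero locally uniformly, as one sees by approximating $Y$ by step functions. Gronwall's inequality with respect to the variation of $A^k$ finishes the proof.

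The last assertion follows from (i), (ii), the uniqueness of the law of a tracer, and the $L^2$ bound on $\log|F_T|$.
\end{proof}

\begin{proof}[Proof of Fact \ref{f:tracer}]
Smooth divergence-free fields have tracers. Mollifying $u$ and using Fact \ref{f:stability}(i) gives a tracer of $u$ on any half-line.

The integral $\int_0^t|u(s,X_s)|^2ds$ has finite mean both for a tracer and under $\bP_0$. Apply Girsanov's theorem up to the time at which this integral reaches $N$, and let $N\to\infty$. We find that the joint law of any $\cG_0$-measurable variable and of $(X,\tilde B)|_{[0,t]}$ has density
\[
\exp\Big(\frac1{2\kappa}\int_0^tu(s,X_s)\cdot dX_s-\frac1{4\kappa}\int_0^t|u(s,X_s)|^2ds\Big)
\]
with respect to the corresponding driftless law. This proves uniqueness, measurability, (i) and (ii). The same argument from a later starting time gives the Markov property. The laws on half-lines are consistent, and they define $\bP_u$.

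For smooth $u$, the $L^2$ estimate for the advection-diffusion equation gives
\[
|\mathrm{Cov}(f(X_s),h(X_{s+t}))|\le e^{-4\pi^2\kappa t}\|f\|\,\|h\| .
\]
This passes to the limit for continuous $f$ and $h$, and extends to $L^2$ by density. The Markov property then gives (iii).
\end{proof}

\begin{proof}[Proof of Fact \ref{f:super}]
The superposition principle of Figalli and Trevisan \cite[Theorem 2.5]{Tre16} states the following. If a weakly continuous curve of probability measures solves a Fokker--Planck equation on $[0,T]$, and the coefficients are integrable with respect to the curve, then the curve is the family of marginals of a solution of the associated martingale problem. After embedding the torus in Euclidean space, this applies to \eqref{eq:fp}, because $\cD$ is locally integrable.

The resulting law is unique. Indeed, Fact \ref{f:tracer}(i) determines the law of $(X,R_0,\tilde B)$. These variables determine $R$, because convexity of $\Phi$ gives
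\[
\frac d{dt}|R_t-R_t'|^2\le2|\nabla u(t,X_t)|\,|R_t-R_t'|^2
\]
for any two solutions. So the laws for different $T$ are consistent. The map from $\omega$ to the law has a Borel graph, since the martingale problem and the marginals are specified by countably many Borel conditions. It is therefore Borel.
\end{proof}

\begin{thebibliography}{BBPS22}

\bibitem[Arn98]{Arn98} L.~Arnold. \emph{Random Dynamical Systems}. Springer, 1998.

\bibitem[AV10]{AV10} A.~Avila and M.~Viana. Extremal Lyapunov exponents: an invariance principle and applications. \emph{Invent. Math.} 181, 2010.

\bibitem[BBPS22]{BBPS22} J.~Bedrossian, A.~Blumenthal and S.~Punshon-Smith. Lagrangian chaos and scalar advection in stochastic fluid mechanics. \emph{J. Eur. Math. Soc.} 24, 2022.

\bibitem[BCM03]{BCM03} G.~Boffetta, A.~Celani and S.~Musacchio. Two-dimensional turbulence of dilute polymer solutions. \emph{Phys. Rev. Lett.} 91, 034501, 2003.

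\bibitem[Ben18]{Ben18} M.~Bena\"im. Stochastic persistence. arXiv:1806.08450.

\bibitem[BFL00]{BFL00} E.~Balkovsky, A.~Fouxon and V.~Lebedev. Turbulent dynamics of polymer solutions. \emph{Phys. Rev. Lett.} 84, 4765, 2000.

\bibitem[BFL01]{BFL01} E.~Balkovsky, A.~Fouxon and V.~Lebedev. Turbulence of polymer solutions. \emph{Phys. Rev. E} 64, 056301, 2001.

\bibitem[BS11]{BS11} J.~W. Barrett and E.~S\"uli. Existence and equilibration of global weak solutions to kinetic models for dilute polymers I. \emph{Math. Models Methods Appl. Sci.} 21, 2011.

\bibitem[BT26]{BT26} F.~Butori and Y.~Tahraoui. Turbulent stretching of FENE dumbbell polymer model via special stochastic scaling and singular limits. arXiv:2605.15742.

\bibitem[Che00]{Che00} M.~Chertkov. Polymer stretching by turbulence. \emph{Phys. Rev. Lett.} 84, 4761, 2000.

\bibitem[CMV05]{CMV05} A.~Celani, S.~Musacchio and D.~Vincenzi. Polymer transport in random flow. \emph{J. Stat. Phys.} 118, 2005.

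\bibitem[CR24]{CR24} W.~Cooperman and K.~Rowan. Exponential scalar mixing for the 2D Navier--Stokes equations with degenerate stochastic forcing. arXiv:2408.02459.

\bibitem[FG95]{FG95} F.~Flandoli and D.~Gatarek. Martingale and stationary solutions for stochastic Navier--Stokes equations. \emph{Probab. Theory Related Fields} 102, 1995.

\bibitem[FK83]{FK83} H.~Furstenberg and Y.~Kifer. Random matrix products and measures on projective spaces. \emph{Israel J. Math.} 46, 1983.

\bibitem[FT24]{FT24} F.~Flandoli and Y.~Tahraoui. Stretching of polymers and turbulence: Fokker Planck equation, special stochastic scaling limit and stationary law. arXiv:2410.00520.

\bibitem[HM06]{HM06} M.~Hairer and J.~C. Mattingly. Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing. \emph{Ann. of Math.} 164, 2006.

\bibitem[HN18]{HN18} A.~Hening and D.~H. Nguyen. Coexistence and extinction for stochastic Kolmogorov systems. \emph{Ann. Appl. Probab.} 28, 2018.

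\bibitem[HS26]{HS26} M.~Hairer and D.~Stacy. Asymptotics of Lyapunov exponents and phase transitions for fluids with degenerate forcing. arXiv:2607.05097.

\bibitem[JLLO06]{JLLO06} B.~Jourdain, C.~Le~Bris, T.~Leli\`evre and F.~Otto. Long-time asymptotics of a multiscale model for polymeric fluid flows. \emph{Arch. Ration. Mech. Anal.} 181, 2006.

\bibitem[Led86]{Led86} F.~Ledrappier. Positivity of the exponent for stationary sequences of matrices. In \emph{Lyapunov Exponents}, Lecture Notes in Math. 1186. Springer, 1986.

\bibitem[Lum69]{Lum69} J.~L. Lumley. Drag reduction by additives. \emph{Annu. Rev. Fluid Mech.} 1, 1969.

\bibitem[Lum73]{Lum73} J.~L. Lumley. Drag reduction in turbulent flow by polymer additives. \emph{J. Polym. Sci. Macromol. Rev.} 7, 1973.

\bibitem[Mas13]{Mas13} N.~Masmoudi. Global existence of weak solutions to the FENE dumbbell model of polymeric flows. \emph{Invent. Math.} 191, 2013.

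\bibitem[MMP12]{MMP12} J.~C. Mattingly, S.~A. McKinley and N.~S. Pillai. Geometric ergodicity of a bead-spring pair with stochastic Stokes forcing. \emph{Stochastic Process. Appl.} 122, 2012. arXiv:0902.4496.

\bibitem[PMP06]{PMP06} P.~Perlekar, D.~Mitra and R.~Pandit. Manifestations of drag reduction by polymer additives in decaying, homogeneous, isotropic turbulence. \emph{Phys. Rev. Lett.} 97, 264501, 2006.

\bibitem[Sim87]{Sim87} J.~Simon. Compact sets in the space $L^p(0,T;B)$. \emph{Ann. Mat. Pura Appl.} 146, 1987.

\bibitem[Tre16]{Tre16} D.~Trevisan. Well-posedness of multidimensional diffusion processes with weakly differentiable coefficients. \emph{Electron. J. Probab.} 21, 2016.

\end{thebibliography}

\end{document}
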